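# The Atiyah Lie algebra and the positivity of ch₄ on hyperkähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Fujiki constant of $\mathrm{ch}_4$ is positive on every compact irreducible hyperkähler manifold of dimension $2n\ge4$. This was conjectured by Sawon and by Beckmann–Song, and was known in dimension four. The proof applies a Hodge index theorem to the "Weyl tensor" of the metric Lie algebra $T_X[-1]$. The same method bounds $b_3$ explicitly for all $n\geq 3$. It shows that $b_3\neq0$ forces $b_2<6+4\log_2 n$, and forces the sharp bound $b_2\le7$ for sixfolds. We also bound all Chern numbers explicitly in terms of the dimension.

## 1. Introduction

Throughout, $X$ is a simply connected compact Kähler manifold of dimension $2n\ge4$ such that $H^0(\Omega_X^2)$ is spanned by a symplectic form $\sigma$. Let $T$ be its holomorphic tangent bundle and $q_X$ its Beauville–Bogomolov form.

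A characteristic class $\alpha\in H^{4k}(X)$ has a Fujiki constant $C(\alpha)$, defined by $\int_X\alpha\beta^{2n-2k}=C(\alpha)q_X(\beta)^{n-k}$ for $\beta\in H^2(X)$. It is well known that $C(1)>0$ and $C(c_2)>0$. Write the Riemann–Roch polynomial as
$$\int_X e^\beta\,\mathrm{td}_X=A_0q_X(\beta)^n+A_1q_X(\beta)^{n-1}+\dots+A_n,$$
and put
$$\rho=1-\frac{2nA_0A_2}{(n-1)A_1^2},\qquad M=\frac{(2n-1)C(c_2)^2}{(2n-3)C(1)}>0 .$$
Let $b_\Gamma$ denote the Rozansky–Witten invariant of a trivalent graph $\Gamma$. Let $\Theta$ be the theta graph and $\Theta_k$ the necklace with $k$ beads. As we recall in Lemma 1,
$$\rho=-\frac{b_{\Theta^{n-2}\Theta_2}}{b_{\Theta^n}},\qquad C(\mathrm{ch}_4)=\frac5{12}\,\rho M. \tag{1}$$

Sawon conjectured that $\rho>0$. This is the case $k=2$ of [Sa, Conjecture 1], and it is the case on which his application to $b_2$ rests. Beckmann and Song independently predicted that $C(\mathrm{ch}_4)>0$, which is the hypothesis of their bound in [BS, Theorem 1.1].

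### Previous results

* The inequality $\rho>0$ holds for $n=2$ [Sa], by Guan's bounds on Betti numbers [Gu]. The best lower bound I know in general dimension is $\rho\ge-1/3$. It is equivalent to the Segre inequality $C(c_2^2-c_4)\ge0$ of Fu–Wang–Wang–Zheng [FWWZ].
* In the other direction, Guan, Sawon and Beckmann–Song [Gu, Sa, BS] proved
$$\rho\le\frac1{b_2+2n-2}. \tag{2}$$
* One has $b_2\le23$ for $n=2$ [Gu] and for $n=3$ [FWWZ]. For $n=3$, [FWWZ] also shows that $b_3\ne0$ implies $b_2\le18$.
* Fu–Wang–Zheng [FWZ] prove $b_2\le 8n+13$ for $n\ge5$, and $b_2\le46$ for $n=4$, where they announce $24$. They use the recent proofs of the SYZ conjecture [EM, O1] and assume a proposition of [O2].
* By [EFGMS] and [EM, O1], there are finitely many deformation types with $b_2\ge5$ in each dimension. This does not cover $b_2=3,4$. I know of no explicit bound in general dimension for $b_3$ or for the Chern numbers.

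### New results

**Theorem A.** *For every $X$,*
$$\rho\ \ge\ \frac1{(n+3)(2n+1)} .$$
*In particular $b_{\Theta^{n-2}\Theta_2}<0$, $C(\mathrm{ch}_4)>0$, and $b_2\le 2n^2+5n+5$.*

Equality holds for $K3^{[2]}$, where $\rho=1/25$ and $b_2=23$.

**Theorem B.** *For every $X$,*
$$\Big((n-1)(2n+1)+\frac{b_3}2\Big)\big(1+(2n-9)\rho\big)\le4(n-1)^2. \tag{3}$$
*Consequently:*

1. *$b_3\le28$ if $n=3$, $b_3\le24$ if $n=4$, and $b_3<2(n-1)(2n-5)$ if $n\ge5$.*
2. *Suppose $b_3\ne0$. Then $b_2\le7$ if $n=3$, $b_2\le10$ if $n=4$, and $b_2<6+4\log_2n$ for all $n\ge3$.*

Equality holds in (3) for $K3^{[2]}$ and for the generalized Kummer fourfold, where $\rho=1/9$ and $b_3=8$. The generalized Kummer sixfold attains the bound $b_2\le 7$.

Put $s_{2k}=(2k)!\,\mathrm{ch}_{2k}(T)$.

**Theorem C.** *Every trivalent graph $\Gamma$ with $2n$ vertices satisfies $|b_\Gamma|<24^n(2n)!$. If $k_1+\dots+k_j=n$, then*
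$$\Big|\int_X s_{2k_1}\cdots s_{2k_j}\Big|<24^n\,(2n)!\,(2n-1)!! .$$
*Hence in each dimension these manifolds lie in finitely many complex cobordism classes, with no restriction on $b_2$.*

**Theorem D.** *There are absolute constants $c$ and $n_0$ such that $b_2\le c\,n\log n$ for every $X$, and $b_2\le4n+2$ whenever $n\ge n_0$ and $H^{\mathrm{odd}}(X,\mathbb Q)=0$.*

None of the proofs uses Lagrangian fibrations. The bounds on $b_2$ improve on [FWZ] when $b_3\ne0$, and for large $n$ when the odd cohomology vanishes. In the remaining cases they are unconditional but numerically weaker. I do not prove the cases $k\ge3$ of Sawon's conjecture, or the exact formula for $C(\mathrm{ch}_4)$ proposed in [BS, Conjecture 1.2].

### The idea

Roberts and Willerton [RW], building on Kapranov [Ka], show that $\mathfrak g=T[-1]$ is a metric Lie algebra and that every morphism in the derived category is $\mathfrak g$-equivariant. A metric Lie algebra has a curvature tensor $([a,b],[c,d])$, whose Ricci tensor is the Killing form up to sign. These two tensors have the *same* square, namely the graph $\Theta_2$. So the square of the Weyl part is a combination of $\Theta_2$ and $\Theta^2$. Hodge theory determines its sign, and Theorem A follows.

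## 2. The Lie algebra and its Hodge theory

Fix a Ricci-flat Kähler metric on $X$. Its holonomy is $Sp(n)$, and $H^*(X,\mathcal O_X)=\mathbb C[\bar\sigma]/(\bar\sigma^{n+1})$.

### 2.1. Tensor calculus

Concretely, working with $\mathfrak g=T[-1]$ means treating both $T$ and the $(0,1)$-forms as odd and applying the Koszul sign rule. We write $H^q(\mathfrak g^{\otimes l})$ for $H^q(X,T^{\otimes l})$ with this rule, so $q$ is always the form degree. We use the following facts from [RW, §6].

* **(L1)** The form $\sigma$ is a nondegenerate *symmetric* form $g$ on $\mathfrak g$. The trace of the identity of $\mathfrak g$ is $D=-2n$.
* **(L2)** The Atiyah class of $T$ gives a totally *antisymmetric* tensor $f\in H^1(\mathfrak g^{\otimes3})$ that satisfies the Jacobi identity. It is represented by the curvature form.
* **(L3)** The adjoint action of $\mathfrak g$, extended by the Leibniz rule, annihilates every class in $H^q(\mathfrak g^{\otimes l})$. Indeed, such a class is a morphism from the trivial module $\mathcal O_X$, and all morphisms are module maps.

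We use abstract indices, with repeated indices contracted by $g$. The tensors $f$, $g$ and $\bar\sigma$ are even. We may therefore compute exactly as with the structure constants of an ordinary metric Lie algebra in an orthonormal basis, with $g_{aa}=D$.

For $q\le n$ and $x,y\in H^q(\mathfrak g^{\otimes l})$, define $\langle x,y\rangle\in\mathbb C$ by
$$x_{a_1\dots a_l}\,y_{a_1\dots a_l}=\langle x,y\rangle\,\bar\sigma^q .$$
Define classes $I,K$ of form degree two and numbers $\theta,\theta_2$ by
$$I_{abcd}=f_{abe}f_{cde},\qquad K_{ac}=I_{abcb},\qquad K_{aa}=\theta\bar\sigma,\qquad\theta_2=\langle K,K\rangle .$$
The tensor $K$ is symmetric, and $I_{abcd}=-I_{bacd}=I_{cdab}$. Regrouping factors gives
$$I_{abcd}I_{abcd}=(f_{abe}f_{abh})(f_{cde}f_{cdh})=K_{eh}K_{eh},$$
that is,
$$\langle I,I\rangle=\langle K,K\rangle=\theta_2. \tag{4}$$

The following lemma is known [HS, Sa, BS]. We include the computation to fix the signs.

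**Lemma 1.** *We have $\theta\ne0$ and $\rho=-\theta_2/\theta^2$, and (1) holds.*

*Proof.* Identify symmetric 2-tensors on $\mathfrak g$ with 2-forms on $T$, so that $g$ corresponds to $\sigma$. A general 2-form at a point can be written $\eta=\sum t_i\,dp_i\wedge dq_i$, where $\sigma=\sum dp_i\wedge dq_i$. Traces on $\mathfrak g$ are supertraces, so $\eta_{aa}=-2\sum t_i$ and $\eta_{ab}\eta_{ab}=-2\sum t_i^2$. Hence
$$\eta\,\sigma^{n-1}=-\frac{\eta_{aa}}{2n}\sigma^n,\qquad \eta^2\sigma^{n-2}=\frac{(\eta_{aa})^2+2\eta_{ab}\eta_{ab}}{4n(n-1)}\sigma^n .$$
These polynomial identities remain valid with coefficients in the even $(0,*)$-forms.

Up to a nonzero constant, $K\in H^{2,2}(X)$ is the trace of the square of the Atiyah class, hence a nonzero multiple of $c_2$. Since $C(c_2)\neq0$, we get $\theta\ne0$. With $\rho'=-\theta_2/\theta^2$, we also get
$$\frac{\int c_2^2(\sigma\bar\sigma)^{n-2}\cdot\int(\sigma\bar\sigma)^n}{\big(\int c_2(\sigma\bar\sigma)^{n-1}\big)^2}=\frac n{n-1}(1-2\rho'). \tag{5}$$
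By [Sa, §6], the left side equals $\frac n{n-1}(1+2b_{\Theta^{n-2}\Theta_2}/b_{\Theta^n})$. Thus $\rho'=-b_{\Theta^{n-2}\Theta_2}/b_{\Theta^n}$.

Since $\binom{2j}{j}\int\alpha(\sigma\bar\sigma)^j=C(\alpha)q_X(\sigma+\bar\sigma)^j$, equation (5) says that $C(c_2^2)=(1-2\rho')M$. The relation $7C(c_2^2)-4C(c_4)=5M$ of [BS, Corollary 2.6] then gives $C(c_4)=\frac12(1-7\rho')M$. Substituting into
$$A_0=\frac{C(1)}{(2n)!},\qquad A_1=\frac{C(c_2)}{12\,(2n-2)!},\qquad A_2=\frac{3C(c_2^2)-C(c_4)}{720\,(2n-4)!}$$
gives $\rho=\rho'$. Finally, $\mathrm{ch}_4=(c_2^2-2c_4)/12$ gives the second formula in (1). ∎

### 2.2. Real classes

After scaling $\sigma$, there is a parallel antiunitary map $J\colon T\to T$ such that $J^2=-1$ and $\sigma(u,Jv)$ is the Hermitian metric. The metric identifies $\Lambda^{0,1}$ with $T$. In any unitary basis of the form $e_1,Je_1,\dots,e_n,Je_n$ we have $\bar\sigma=\sum e_i\wedge Je_i$.

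Let $J$ act on every factor of $\Lambda^{0,q}\otimes T^{\otimes l}$. This action is compatible with products, permutations and contractions, and it fixes $g$ and $\bar\sigma$.

The holonomy algebra $\mathfrak{sp}(n)$ is the $J$-fixed part of $\mathrm{Sym}^2T$, and the Riemann tensor lies in $\mathfrak{sp}(n)\otimes_{\mathbb R}\mathfrak{sp}(n)$. So, after multiplying $f$ by a nonzero constant, we may assume that the curvature form representing $f$ is $J$-fixed. This does not change $\theta_2/\theta^2$.

The Lefschetz theory in the next two lemmas goes back to Verbitsky [Ve]. We give the proofs.

**Lemma 2.** *The Dolbeault Laplacian $\Delta$ on $T^{\otimes l}$-valued $(0,*)$-forms commutes with $J$, with $L=\bar\sigma\wedge{}$, and with $L^*$.*

*Proof.* The canonical bundle has a parallel trivialization. So $\Lambda^{0,*}$ is the spinor bundle, and $2\Delta$ is the square of the twisted Dirac operator. The scalar curvature is zero, so the Lichnerowicz formula reads
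$$2\Delta=\nabla^*\nabla+\mathcal R, \tag{6}$$
where $\mathcal R$ is Clifford multiplication by the curvature of $T^{\otimes l}$.

At each point, $\mathcal R$ is a real linear combination of operators $A\otimes B$, where $A\in\mathfrak{sp}(n)$ acts on $\Lambda^{0,*}$ and $B\in\mathfrak{sp}(n)$ acts on $T^{\otimes l}$. Each such operator commutes with $J$, $L$ and $L^*$. These three maps are parallel, so they also commute with $\nabla^*\nabla$. ∎

Thus $J$ acts on cohomology through harmonic representatives. Call the fixed classes *real*. Harmonic projection commutes with $J$, so a $J$-fixed $\bar\partial$-closed form has a real class. In particular, every class built from $f,g,\bar\sigma$ with real coefficients is real, and $\theta,\theta_2\in\mathbb R$.

**Lemma 3.** *Let $E\subset\mathfrak g^{\otimes l}$ be a parallel $J$-invariant subbundle.*

1. *The pairing $\langle\,,\rangle$ on $H^q(E)$ is nondegenerate for $q\le n$.*
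2. *On $H^1(E)$, the form $\langle x,Jy\rangle$ is a nonzero real multiple of the $L^2$ product of harmonic representatives.*
3. *(Hodge index theorem.) Let $l$ be even. On the real classes in $H^2(E)$, the form $(-1)^{l/2}\langle\,,\rangle$ is positive definite on $\bar\sigma H^0(E)_{\mathbb R}$ and negative definite on its orthogonal complement.*

*Proof.* Write $x\cdot y$ for the full contraction. Then
$$\langle x,y\rangle=\int (x\cdot y)\,\bar\sigma^{n-q}\sigma^n\Big/\int\bar\sigma^n\sigma^n. \tag{7}$$

Part 1. The map $L^{n-q}\colon\Lambda^{0,q}\to\Lambda^{0,2n-q}$ is a bundle isomorphism. By Lemma 2 it induces $H^q(E)\cong H^{2n-q}(E)$. Now apply Serre duality and $E\cong E^*$.

Part 2. The contraction on $T^{\otimes l}$ is $\pm\sigma^{\otimes l}$. So $v\cdot Jw$ is $\varepsilon$ times the Hermitian product of $v$ and $w$, for a sign $\varepsilon$ depending only on $l$. For $(0,1)$-forms, $n\,\xi\wedge J\xi'\wedge\bar\sigma^{n-1}$ is the Hermitian product of $\xi$ and $\xi'$ times $\bar\sigma^n$. Insert these two facts into (7).

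Part 3. The tensor $g^{\otimes l/2}$ is $J$-fixed and has square $D^{l/2}$. Hence $\varepsilon=(-1)^{l/2}$.

Let $x$ be a real harmonic $E$-valued $(0,2)$-form. Write $x=\bar\sigma s+x_0$ with $L^*x_0=0$. By Lemma 2, both $s$ and $x_0$ are real and harmonic. Summands of these two types are orthogonal for (7), because $x_0\bar\sigma^{n-1}=0$.

At a point, choose a $J$-fixed orthonormal basis $v_A$ of $E$. This is possible because $J^2=1$ on $E$. Write $x=\sum\eta_A\otimes v_A$, so that $x\cdot x=\varepsilon\sum\eta_A^2$. Each $\eta_A$ is $J$-fixed. By the spectral theorem for quaternionic Hermitian matrices, a $J$-fixed 2-form is $\eta=\sum t_i\,e_i\wedge Je_i$ in a suitable unitary basis, with all $t_i$ real. Then
$$\eta^2\bar\sigma^{n-2}=\frac{(\sum t_i)^2-\sum t_i^2}{n(n-1)}\,\bar\sigma^n .$$
For $\eta\neq0$, the coefficient is positive if $\eta$ is a multiple of $\bar\sigma$. It is negative if $L^*\eta=0$, that is, if $\sum t_i=0$. Apply this to $\bar\sigma s$ and to $x_0$, and integrate. ∎

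## 3. Proof of Theorem A

For a symmetric tensor $S$, put
$$(S\wedge g)_{abcd}=S_{ac}g_{bd}+S_{bd}g_{ac}-S_{ad}g_{bc}-S_{bc}g_{ad}.$$
Then $(S\wedge g)_{abcb}=(D-2)S_{ac}+S_{bb}\,g_{ac}$. As in Riemannian geometry, define
$$S=\frac1{D-2}\Big(K-\frac{\theta\bar\sigma}{2(D-1)}\,g\Big),\qquad W=I-S\wedge g\ \in H^2(\mathfrak g^{\otimes4}).$$
The class $W$ is real. We have $S_{bb}=\theta\bar\sigma/(2(D-1))$, so $(S\wedge g)_{abcb}=K_{ac}$ and $W_{abcb}=0$. Since $W$ is antisymmetric in $ab$ and in $cd$, every contraction of two indices of $W$ vanishes.

By the Bochner principle, holomorphic sections of $T^{\otimes4}$ are parallel, so they are the $Sp(n)$-invariant tensors. By the first fundamental theorem of invariant theory, these are spanned by
$$g_{ab}g_{cd},\qquad g_{ac}g_{bd},\qquad g_{ad}g_{bc}.$$
Therefore $W$ is orthogonal to $\bar\sigma H^0(\mathfrak g^{\otimes4})$. Lemma 3(3), with $l=4$, gives $\langle W,W\rangle\le0$.

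On the other hand, $\langle W,S\wedge g\rangle=0$ and $\langle I,S\wedge g\rangle=4\langle K,S\rangle$. Using (4) and $D=-2n$, we obtain
$$
\begin{aligned}
\langle W,W\rangle&=\langle I,I\rangle-4\langle K,S\rangle
=\theta_2-\frac4{D-2}\Big(\theta_2-\frac{\theta^2}{2(D-1)}\Big)\\
&=\frac{n+3}{n+1}\,\theta_2+\frac{\theta^2}{(n+1)(2n+1)} .
\end{aligned}
$$
Since $\theta$ is real and nonzero, it follows that
$$\rho=-\frac{\theta_2}{\theta^2}\ge\frac1{(n+3)(2n+1)} .$$

The sign statements follow from (1) and $b_{\Theta^n}>0$ [HS]. By (2), we have $b_2+2n-2\le(n+3)(2n+1)$, which is $b_2\le2n^2+5n+5$. ∎

**Remark.** Irreducibility is essential. On a product of two K3 surfaces $\mathrm{ch}_4=0$. There $T^{\otimes4}$ has further parallel sections, and a trace-free class need not be orthogonal to them.

## 4. Proof of Theorem B

Let $F\subset\mathfrak g^{\otimes2}$ be the bundle of trace-free symmetric tensors. As an ordinary bundle, $F$ is the primitive part of $\Lambda^2T\cong\Omega^2_X$. It is even, and it comes from an irreducible representation of $Sp(n)$. Since $h^{0,1}=h^{3,0}=0$,
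$$r:=\operatorname{rk}F=(n-1)(2n+1),\qquad m:=h^1(F)=h^{2,1}=b_3/2 .$$

By the Bochner principle and Schur's lemma, $H^0(F\otimes F)$ is one-dimensional. So by Lemma 3(3), the form on $H^2(F\otimes F)_{\mathbb R}$ is Lorentzian: it has exactly one positive direction.

Identify $F\otimes F$ with $\operatorname{End}F$ using the contraction on $F$. For symmetric $A,B$ we have $\operatorname{tr}(AB)=\langle A,B\rangle\bar\sigma^2$. We will apply the reverse Cauchy–Schwarz inequality to two classes in this space.

### The Casimir class

Define endomorphisms of $\mathfrak g^{\otimes2}$, of form degree two, by
$$N_{ab,cd}=K_{ac}g_{bd}+g_{ac}K_{bd},\qquad U_{ab,cd}=I_{acbd},\qquad Z=N-2U .$$
If $(\mathrm{ad}_e)_{ac}=f_{eac}$, then
$$Z=-(\mathrm{ad}_e\otimes1+1\otimes\mathrm{ad}_e)(\mathrm{ad}_e\otimes1+1\otimes\mathrm{ad}_e).$$
So $Z$ is the Casimir operator, and by (L3) it annihilates $H^*(\mathfrak g^{\otimes2})$.

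The operator $Z$ is symmetric, commutes with the flip $\tau$, and kills $g$. Hence $Z_F=\frac12(1+\tau)Z$ is a real symmetric class in $H^2(\operatorname{End}F)$ that annihilates $H^1(F)$.

We need the following traces on $\mathfrak g^{\otimes2}$, with powers of $\bar\sigma$ omitted.

| $A$ | $N$ | $U$ | $N^2$ | $NU$ | $U^2$ |
|---|---|---|---|---|---|
| $\operatorname{tr}A$ | $2D\theta$ | $0$ | $2D\theta_2+2\theta^2$ | $0$ | $\theta_2$ |
| $\operatorname{tr}\tau A$ | $2\theta$ | $-\theta$ | $4\theta_2$ | $-2\theta_2$ | $\theta_2/2$ |

All entries except the last follow directly from $I_{acbb}=0$, $I_{cbba}=-K_{ca}$ and (4). For the last, contract the Jacobi identity
$$I_{acbd}+I_{cbad}+I_{bacd}=0$$
with $I_{acbd}$. The second and third terms contribute equally, as one sees by exchanging $a$ and $c$. So each contributes $-\theta_2/2$, and $\operatorname{tr}\tau U^2=I_{acbd}I_{cbda}=\theta_2/2$.

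The table gives
$$\operatorname{tr}Z_F=(D+2)\theta\,\bar\sigma,\qquad\langle Z_F,Z_F\rangle=\theta^2+(D+9)\theta_2. \tag{8}$$

### A class built from $H^1(F)$

On $H^1(F)$ the pairing is skew and $J^2=-1$. By Lemma 3(2), there is a basis of harmonic forms $x_i,y_i$, for $1\le i\le m/2$, with $y_i=\pm Jx_i$ and
$$\langle x_i,y_j\rangle=\delta_{ij},\qquad\langle x_i,x_j\rangle=\langle y_i,y_j\rangle=0 .$$
Using capital letters for indices of $F$, put
$$\Pi_{AB}=\sum_i\big(x_{i,A}\wedge y_{i,B}-y_{i,A}\wedge x_{i,B}\big).$$
This form is $\bar\partial$-closed, symmetric in $A,B$, and $J$-fixed. In cohomology we have $\operatorname{tr}\Pi=m\bar\sigma$, $\Pi x_j=-\bar\sigma x_j$ and $\Pi y_j=-\bar\sigma y_j$. Hence $\Pi^2=-\bar\sigma\Pi$. Also $Z_F\Pi=0$, because $Z_F$ kills each $x_i$ and $y_i$.

The real class $Q=\bar\sigma\,\mathrm{id}_F+\Pi$ therefore satisfies
$$\langle Q,Q\rangle=r+2m-m=r+m>0,\qquad\langle Z_F,Q\rangle=(D+2)\theta .$$
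The reverse Cauchy–Schwarz inequality says that $\langle Q,Q\rangle\langle Z_F,Z_F\rangle\le\langle Z_F,Q\rangle^2$. By (8), this is
$$(r+m)\big(\theta^2+(D+9)\theta_2\big)\le(D+2)^2\theta^2 .$$
Dividing by $\theta^2$ gives (3).

### The consequences

For $n\ge5$, Theorem A gives $1+(2n-9)\rho>1$. Hence $m<4(n-1)^2-r=(n-1)(2n-5)$.

For $n=3,4$, inserting (2) into (3) gives
$$b_3\le4+\frac{96}{b_2+1}\quad(n=3),\qquad b_3\le18+\frac{72}{b_2+5}\quad(n=4). \tag{9}$$
Since $b_2\ge3$ and $b_3=2m$ is divisible by $4$, part 1 follows.

For part 2 we use Voisin's theorem [Vo]: if $b_3\ne0$, then $b_3\ge2^{\lfloor(b_2-1)/2\rfloor}$, and $b_3\ge2^{b_2/2}$ when $4\mid b_2$. Suppose $b_3\neq 0$.

* If $n=3$ and $b_2\ge8$, then $b_3\ge16$, while (9) gives $b_3<15$.
* If $n=4$ and $b_2\ge11$, then $b_3\ge32$, contrary to part 1.
* For every $n\ge3$, part 1 gives $2^{(b_2-2)/2}\le b_3<4n^2$, so $b_2<6+4\log_2n$. ∎

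## 5. Proof of Theorem C

In this section $f$ denotes the $J$-fixed curvature form. Placing $f$ at the vertices of $\Gamma$ and contracting along the edges gives a $(0,2n)$-form $\Gamma(f)$. Up to a factor independent of $\Gamma$, we have $b_\Gamma=\pm\int\Gamma(f)\sigma^n$. We use three published results.

* $b_{\Theta^n}=48^n\,n!\int\mathrm{td}_X^{1/2}$. Hitchin and Sawon [HS] deduce this from the wheeling theorem.
* The number $\pm\int s_{2k_1}\cdots s_{2k_j}$ is the sum of the invariants of the $(2n-1)!!$ graphs obtained by pairing the spokes of wheels of sizes $2k_1,\dots,2k_j$ [HS].
* $0<\int\mathrm{td}_X^{1/2}<1$ for $n\ge2$ [HS, Ji].

Since $48^n n!\,(2n-1)!!=24^n(2n)!$, it suffices to prove
$$|b_\Gamma|\le(2n-1)!!\;b_{\Theta^n}. \tag{10}$$

Fix a point of $X$. Being $J$-fixed, $f\in\Lambda^{0,1}\otimes\mathrm{Sym}^3T$ defines a quaternionic linear map $(\Lambda^{0,1})^*\to\mathrm{Sym}^3T$. Its singular value decomposition gives a unitary basis $e_i,Je_i$ such that
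$$f=\sum_{i=1}^n\big(e_i\otimes u_i+Je_i\otimes Ju_i\big),$$
where the $2n$ tensors $u_i,Ju_i$ are mutually orthogonal. Then $\Theta(f)=\pm2\sum|u_i|^2\,e_i\wedge Je_i$, with a sign independent of the point. Hence
$$\Theta(f)^n=\pm2^n\prod_i|u_i|^2\;\bar\sigma^n .$$

If $\Gamma$ has an edge joining a vertex to itself, then $\Gamma(f)=0$. Otherwise, the coefficient of $\bar\sigma^n/n!$ in $\Gamma(f)$ is a signed sum of $(2n)!$ complete contractions, each using every $u_i$ and every $Ju_i$ once.

By Cauchy–Schwarz, contracting any set of indices of a tensor $A$ against indices of a tensor $B$ gives a tensor of norm at most $|A||B|$. Adding one vertex at a time, we see that each complete contraction has modulus at most $\prod|u_i|^2$. Thus, pointwise,
$$|\Gamma(f)|\le\frac{(2n)!}{2^nn!}\,|\Theta(f)^n| .$$
Since $\Theta(f)^n/\bar\sigma^n$ has constant sign, integration gives (10).

The Chern numbers are integers, are linear combinations of the numbers just bounded, and determine the complex cobordism class. This proves the last assertion. ∎

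## 6. Proof of Theorem D

Put $h=h^1(T)=b_2-2$, and assume $h\ge4n+1$. We first show, by a generating-function argument in the style of Golod and Shafarevich, that
$$\dim H^*(X,\mathbb C)\le e^{c_1n\log n} \tag{11}$$
for an absolute constant $c_1$.

**Step 1: growth of cohomology.** Let $a_q(k)=h^q(T^{\otimes k})$. For $q<n$, consider the product
$$H^q(T^{\otimes k})\otimes H^1(T)\to H^{q+1}(T^{\otimes(k+1)}).$$
It satisfies $\langle x\otimes\alpha,y\otimes\beta\rangle=\pm\langle x,y\rangle\langle\alpha,\beta\rangle$, with a sign depending only on $q$ and $k$. By Lemma 3(1) it is injective. Hence
$$a_{q+1}(k+1)\ge h\,a_q(k)\qquad(q<n). \tag{12}$$

We also have $a_q(k)\le C_X(k+1)^{2n}(2n)^k$ for some constant $C_X$. Indeed, the operator $\mathcal R$ in (6) has norm $O(k)$ on $T^{\otimes k}$-valued forms. Heat kernel domination [HSU] bounds $a_q(k)$ by $e^{t\|\mathcal R\|}$ times the rank of $\Lambda^{0,q}\otimes T^{\otimes k}$ times the scalar heat trace. That trace is $O(t^{-2n})$ for $0<t\le 1$, and we take $t=1/(k+1)$. This estimate is used only for convergence.

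**Step 2: proof of (11).** Put $z=4/(8n+1)$ and $\phi_q=\sum_ka_q(k)z^k$. These sums are finite because $2nz<1$. By (12),
$$\phi_{q+1}\ge hz\,\phi_q\ge\frac{16n+4}{8n+1}\,\phi_q\qquad(q<n).$$
Serre duality gives $a_q=a_{2n-q}$. Therefore
$$(-1)^n\sum_k\chi(T^{\otimes k})z^k=\phi_n-2\phi_{n-1}+2\phi_{n-2}-\cdots\ \ge\ \phi_n-2\phi_{n-1}\ \ge\ \frac{\phi_n}{8n+2}.$$
By Riemann–Roch,
$$\sum_k\chi(T^{\otimes k})z^k=\int\frac{\mathrm{td}_X}{1-z\,\mathrm{ch}(T)}=(8n+1)\int\mathrm{td}_X\Big(1-4\sum_{j\ge1}\frac{s_{2j}}{(2j)!}\Big)^{-1}.$$
Here $\mathrm{td}_X=\exp\big(-\sum_j\frac{B_{2j}}{2j\,(2j)!}s_{2j}\big)$, where $B_{2j}$ are the Bernoulli numbers. So the last integrand is a power series in the $s_{2j}$ that does not depend on $n$.

Replacing its coefficients by their absolute values and $s_{2j}$ by $t^{2j}$ gives a series with positive radius of convergence. Thus the absolute values of its coefficients in degree $2n$ sum to $e^{O(n)}$. Theorem C now gives $\phi_n\le e^{O(n\log n)}$.

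For $p,q\le n$ we have $h^{p,q}\le a_q(p)\le z^{-p}\phi_n$. The symmetries $h^{p,q}=h^{2n-p,q}=h^{p,2n-q}$ then give (11).

**Step 3: representation theory.** Put $d=b_2+2\ge4n+5$. The Looijenga–Lunts–Verbitsky algebra $\mathfrak{so}(d,\mathbb C)$ acts on $H^*(X,\mathbb C)$. A weight $(\nu_1,\nu_2,\dots)$ occurs in degree $2n+2\nu_1$, and on odd cohomology all its coordinates lie in $\frac12+\mathbb Z$ (see [GKLR, §2]).

If $H^{\mathrm{odd}}\ne0$, the Weyl orbit of such a weight has at least $2^{\lfloor d/2\rfloor-1}$ elements. Then (11) gives $b_2=O(n\log n)$.

Suppose now that $H^{\mathrm{odd}}=0$. Salamon's relation [Sal] is
$$\sum_i(-1)^i(i-2n)^2b_i=\frac n3\sum_i(-1)^ib_i .$$
It says that the mean of $\nu_1^2$ on $H^*(X)$ is $n/12$. So this mean is at least $n/12$ on some irreducible summand $V_\mu$.

Changing the sign of the last coordinate of $\mu$ affects neither this mean nor the dimension. We may therefore assume $n\ge\mu_1\ge\mu_2\ge\dots\ge0$. The mean is the Casimir eigenvalue divided by $\dim\mathfrak{so}(d)$, so
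$$\frac n{12}\le\frac2{d(d-1)}\sum_i\mu_i(\mu_i+d-2i)\le\frac5{2d}\sum_i\mu_i .$$
Thus $\sum\mu_i\ge nd/30$. There are at most $d/2$ coordinates, each at most $n$. Hence the number $j_0$ of coordinates with $\mu_i\ge n/30$ is at least $d/60$.

Every factor in Weyl's dimension formula is at least $1$. Keeping only some of them gives
$$\dim V_\mu\ge\prod_{i<j\le j_0}\Big(1+\frac{\mu_i+\mu_j}{d-i-j}\Big)\ge\Big(1+\frac n{15d}\Big)^{\binom{j_0}2}\ge e^{c_2nd}$$
for an absolute constant $c_2>0$ and all large $n$. Since $d>4n$, this contradicts (11) once $n$ is at least an absolute constant $n_0$.

So for $n\ge n_0$, either $b_2\le4n+2$, or $H^{\mathrm{odd}}\neq0$ and $b_2=O(n\log n)$. For $n<n_0$, Theorem A bounds $b_2$. ∎
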